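\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{main*}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\e}{\epsilon}
\newcommand{\CP}{\mathbb{C\mkern1mu P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Positive sectional curvature on $\CP^2\times\CP^2$}
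\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

No compact simply connected manifold is known which carries a metric of non-negative sectional curvature but none of positive curvature. In the absence of an obstruction, one can still compare the topology of the known examples in the two classes. This is the program of Escher and Ziller \cite{EZ}. They point out that many non-negatively curved manifolds are separated from all known positively curved ones by the cohomology ring alone, and they study families of bundles over $\CP^2$ for which finer invariants are needed. At that time the positively curved examples were the rank one symmetric spaces, certain homogeneous spaces and biquotients, and one further 7-manifold \cite{De,GVZ}. See \cite{Zi} for a survey.

This list has recently become much longer. Brendle and Hung \cite{BH} constructed a metric of positive curvature on $\Sph^2\times\Sph^2$. It was followed by metrics on $\Sph^2\times\Sph^3$ and $\Sph^3\times\Sph^3$ \cite{GFL1,GFL2}, on $\Sph^7\times\Sph^7$ \cite{PS}, on circle bundles over $\Sph^2\times\Sph^2$ \cite{Ot}, and on many exotic spheres \cite{HLY,Ga}. All of these have the rational cohomology of a sphere or of a product of two spheres. Thus a simple difference between the two classes remained: to our knowledge, every positively curved manifold in the literature has all Betti numbers at most two. The purpose of this article is to show that this is not a consequence of positive curvature.

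\smallskip

Recall that a metric has {\it almost positive curvature} if all sectional curvatures are positive at an open and dense set of points. We will show:

\begin{main*} Products of complex projective spaces have the following properties:
\begin{itemize}
\item[(a)] $\CP^2\times\CP^2$ admits a metric with positive sectional curvature.
\item[(b)] For every $n\ge 3$, $\CP^n\times\CP^n$ admits a metric with almost positive curvature.
\end{itemize}
In both cases the metric can be chosen arbitrarily $C^\infty$ close to the product of the Fubini-Study metrics.
\end{main*}

The main result is part (a). It gives a positively curved simply connected 8-manifold with $b_4=3$ and Euler characteristic $9$. It also shows that the failure of Hopf's product conjecture is not confined to products of spheres. Part (b) is obtained along the way. We do not obtain positive curvature for $n\ge3$, and we do not decide the question in \cite{EZ} whether all the 7-manifolds $S_{a,b}$ and $M^t_{a,b}$ studied there admit positive curvature.

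\smallskip

We start with the Cheeger deformation \cite{Ch} of the product metric along the diagonal action of $\SU(3)$. Its planes of zero curvature are tangent to two families of flat tori. The first consists of the products $\gamma\times\gamma$ of a closed geodesic with itself. The second has no analogue on $\Sph^2\times\Sph^2$. It lies in one principal orbit, with a circle of tori through each point. We remove the second family by an invariant deformation. Another deformation gives the first family a second variation of curvature which is non-negative, and positive on a dense open set of tori. Finally, we replace the bi-invariant metric used in the Cheeger deformation by a generic left invariant one. The flats then no longer stay on one torus, but move through the family according to the Euler equation of this metric. Each of them meets the region where the second variation is positive, and a correction term spreads this positivity over the whole flat.

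Several ingredients come from the work on products of spheres. The Cheeger deformation of $\Sph^2\times\Sph^2$ was analyzed by M\"uter \cite{Mu}. The strategy of perturbing it, and of minimizing the curvature transversally to the set of zero planes, is that of \cite{BH}. A proof for $\Sph^2\times\Sph^2$ by a second variation, which also uses a non bi-invariant metric on the group, is given in \cite{SV}. That the Gauss equation turns a first order change of the second fundamental form of a flat torus into a second order gain of curvature is the mechanism of \cite{GFL1}. The use of a group factor to build metrics with almost positive curvature goes back to Wilking \cite{Wi}. Our proof does not depend on the results of these papers, and all computations can be done by hand.

\smallskip

The paper is organized as follows. Section 1 contains preliminaries, and in Section 2 we estimate the curvature near a flat when the metric is deformed. In Section 3 we define a family of metrics on $\CP^n\times\CP^n$ and determine its flats. In Section 4 we compute the second variations and prove part (b). In Section 5 we study the Euler equation and prove part (a).

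\section{Preliminaries}

Our sign convention is such that $R(X,Y,Y,X)=\langle R(X,Y)Y,X\rangle$ is the sectional curvature of an orthonormal pair. The product of two 1-forms is $\lambda\theta=\frac12(\lambda\otimes\theta+\theta\otimes\lambda)$.

\bigskip
\begin{center}{\it Families of functions.}\end{center}
\bigskip

Let $Z$ be a compact submanifold of a manifold $N$. We say that a smooth function $f$ on $N$ {\it vanishes cleanly} along $Z$ if $f$ and $df$ vanish at all points of $Z$ and the Hessian of $f$ is positive definite on the normal bundle of $Z$.

Let $f_p$ be a smooth family of functions, with $p$ near $0\in\R^l$, such that $f_0$ vanishes cleanly along $Z$. Choose a closed tubular neighborhood $\cU$ of $Z$ so small that $f_0$ has positive definite Hessian on each of its fibers $\cU_z$, $z\in Z$, which we regard as Euclidean discs. For small $p$ the function $f_p$ is strictly convex on $\cU_z$. By the implicit function theorem it has an interior minimum point $\zeta_p(z)\in\cU_z$, which depends smoothly on $(p,z)$ and satisfies $\zeta_0(z)=z$. We set $m_p(z)=f_p(\zeta_p(z))$.

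\begin{lem}\label{min} For small $p$ the following holds.
\begin{itemize}
\item[(a)] If $f_p$ and $df_p$ vanish at $z\in Z$, then $m_p$ and $dm_p$ vanish at $z$, and $f_p>0$ on $\cU_z\setminus\{z\}$.
\item[(b)] Write $p=(p',\e)$ with $\e\in\R$. Assume that $f_p$, $df_p$ and $\partial_\e f_p$ vanish at all points of $Z$ whenever $\e=0$. Then $m_p=\e^2q_p$ for a smooth family of functions $q_p$ on $Z$.
\item[(c)] In the situation of (b), fix $p'$ and let $\tilde f_\e=f_{(p',\e)}+\e^2\ell+O(\e^3)$ be a second smooth family. If $q_{(p',0)}+\ell>0$ on $Z$, then $\tilde f_\e>0$ on $\cU$ for all small $\e\ne0$.
\end{itemize}
\end{lem}
\begin{proof}
In (a) strict convexity implies $\zeta_p(z)=z$, and the claims follow from the chain rule. For the same reason $m_p$ and $\partial_\e m_p$ vanish at $\e=0$ in (b). In (c), choose a smaller tube $\cU'$ such that $q_{(p',0)}(z)+\ell(\zeta)\ge c>0$ for all $z\in Z$ and $\zeta\in\cU'_z$. Since $f_p(\zeta)\ge m_p(z)$, we have $\tilde f_\e\ge c\,\e^2+O(\e^3)$ on $\cU'$. On $\cU\setminus\cU'$ the function $\tilde f_0$ has a positive lower bound by (a).
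\end{proof}

\bigskip
\begin{center}{\it Flats.}\end{center}
\bigskip

Regard $f=R(X,Y,Y,X)$ as a function on the manifold of pairs of tangent vectors. Consider a curve of pairs whose base point has velocity $\nu$, and let $X',Y'$ be the covariant derivatives. Then
\begin{equation}\label{df}
f'=(\nabla_\nu R)(X,Y,Y,X)+2\langle R(X,Y)Y,X'\rangle+2\langle R(Y,X)X,Y'\rangle ,
\end{equation}
and by the second Bianchi identity
\begin{equation}\label{bianchi}
(\nabla_\nu R)(X,Y,Y,X)=(\nabla_XR)(\nu,Y,Y,X)+(\nabla_YR)(\nu,X,X,Y).
\end{equation}

By a {\it flat} we mean a totally geodesic immersion of $\R^2$ whose induced metric has constant coefficients. We denote the coordinates by $s_1,s_2$ and set $X=\partial_1$, $Y=\partial_2$. Along a flat $X$ and $Y$ are parallel and $R(X,Y)Y=R(Y,X)X=0$. Hence \eqref{df} and \eqref{bianchi} imply the first part of the following lemma.

\begin{lem}\label{flat}
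A tangent plane $\sigma$ of a flat is a critical point of the sectional curvature, with value $0$. If $g_\e=g+\e k+O(\e^2)$ and if $\sigma_\e$ is a smooth curve of planes with $\sigma_0=\sigma$, then the derivative of $\sec_{g_\e}(\sigma_\e)$ at $\e=0$ is
$$
L(k)=\frac{\partial_1\partial_2k_{12}-\frac12\,\partial_1^2k_{22}-\frac12\,\partial_2^2k_{11}}{|X\wedge Y|^2}.
$$
\end{lem}
\begin{proof}
By the first part we can take $\sigma_\e=\sigma$. The second fundamental form of the flat in the metric $g_\e$ is $O(\e)$. By the Gauss equation, the derivative is thus the linearization of the Gauss curvature of the induced metric, which is $L(k)$.
\end{proof}

We will also use the following observation. Regard a symmetric 2-tensor $k$ as a function on the tangent bundle. We say that $k$ {\it vanishes to second order} on a flat if this function and its differential vanish at all vectors tangent to the flat. An example is the product of two 1-forms which restrict to zero on the flat. In this case the Euler-Lagrange equations show that straight lines in the flat are geodesics of $g+k$ as well. Hence it is a flat for $g+k$, and its tangent vectors have the same dual covectors in both metrics.

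\bigskip
\begin{center}{\it Complex projective space.}\end{center}
\bigskip

Let $n\ge2$ and $G=\SU(n+1)$, with the inner product $\langle A,A'\rangle=-\frac12\tr AA'$ on its Lie algebra $\fg$. We give $\CP^n$ the metric induced from the unit sphere in $\C^{n+1}$, so that $1\le\sec\le4$. Points are represented by unit column vectors $x$, and tangent vectors by vectors $v$ with $x^*v=0$. The K\"ahler form $\omega$ satisfies $\omega(v,iv)=|v|^2$, and the 1-form $\alpha=\Im(x^*dx)$ on the sphere satisfies $d\alpha=2\omega$. The $\fg$-valued 1-form
$$
\mu(v)=vx^*-xv^*
$$
is the moment map, i.e. $\langle\mu(v),A\rangle$ is the inner product of $v$ with the action field of $A\in\fg$. It maps the unit tangent bundle equivariantly onto the adjoint orbit $\cO$ of $\diag(i,-i,0,\dots,0)$, whose elements have length one. The unit vectors with $\mu(v)=u$ are the tangent vectors of a single closed geodesic
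\begin{equation}\label{geod}
\gamma(s)=\tfrac1{\sqrt2}\,(e^{is}e_++e^{-is}e_-)=\exp(su)\,\gamma(0),
\end{equation}
where $e_\pm$ are unit eigenvectors of $u$ with eigenvalues $\pm i$.

We set $M=\CP^n\times\CP^n$, with product metric $g_0$ and points $(x,y)$. A subscript on $\mu$, $\omega$ or $\alpha$ refers to the first or second factor. We let
$$
w=y^*x .
$$
Then $|w|$ is the cosine of the distance between $x$ and $y$, and $|w|^2$ is a smooth function on $M$.

\section{Curvature near a deformed flat}

Fix $t>0$. In this section $G\times M$ carries the product $\hat g_0$ of the bi-invariant metric $\frac1t\langle\ ,\ \rangle$ and $g_0$. Let $\gamma_1,\gamma_2$ be unit speed geodesics in $\CP^n$ such that $u_1=\mu(\dot\gamma_1)$ and $u_2=\mu(\dot\gamma_2)$ commute. Then
\begin{equation}\label{lift}
T(s_1,s_2)=\big(\exp(-ts_1u_1-ts_2u_2),\ \gamma_1(s_1),\ \gamma_2(s_2)\big)
\end{equation}
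is a flat. The vector fields $\nu_1=(0,i\dot\gamma_1,0)$ and $\nu_2=(0,0,i\dot\gamma_2)$ are normal to $T$ and parallel.

\begin{prop}\label{gain}
Let $\hat g_\e$ be a smooth deformation of $\hat g_0$. Assume that the curvature of the induced metric on $T$ satisfies $R^T(X,Y,Y,X)=\e^2K+O(\e^3)$, and that the second fundamental form of $T$ is $\e B+O(\e^2)$ with $B=B^1\nu_1+B^2\nu_2$. For $\{i,j\}=\{1,2\}$ set $C_i=\partial_jB^i_{ii}-\partial_iB^i_{12}$, and assume that
\begin{equation}\label{cond}
\partial_iB^i_{jj}=\partial_jB^i_{12},\qquad \partial_jC_i=4B^i_{jj}.
\end{equation}
If $\sigma_\e$ is any smooth curve of planes such that $\sigma_0$ is tangent to $T$, then
$$
|X\wedge Y|^2\,\sec_{\hat g_\e}(\sigma_\e)\ \ge\ \e^2\Big(K-\sum_{i=1}^2\big(\det B^i+\tfrac14C_i^2\big)\Big)+O(\e^3).
$$
\end{prop}
\begin{proof}
Expand the curvature of $\hat g_\e$, as a function on pairs of vectors, as $f^0+\e f^1+\e^2f^2+O(\e^3)$. At the pair $(X,Y)$ we have $df^0=0$, and the Gauss equation gives
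$$
f^0=f^1=0,\qquad f^2=K-\det B^1-\det B^2 .
$$

We next compute $df^1$, working modulo $O(\e^2)$. The tangential parts of $R(X,Y)Y$ and $R(Y,X)X$ vanish to this order. The Codazzi equation and the first condition in \eqref{cond} thus give
\begin{align*}
R(X,Y)Y&\equiv\e(\nabla_XB_{22}-\nabla_YB_{12})\equiv\e\, C_2\,\nu_2,\\
R(Y,X)X&\equiv\e(\nabla_YB_{11}-\nabla_XB_{12})\equiv\e\, C_1\,\nu_1 .
\end{align*}
Now apply the product rule to the right hand side of \eqref{bianchi}. The tangential parts of $\nabla_XX,\nabla_XY,\nabla_YY$ are $O(\e)$, as is the curvature tensor on three tangent vectors, and so they do not contribute. In the terms containing the normal parts $\e B_{ij}$ we can use the curvature tensor of the product metric. Those containing $B_{12}$ also contain both $X$ and $Y$. They vanish, since $Y$ has no component in the first copy of $\CP^n$ and $X$ has none in the second. The remaining ones are $R(B_{11},Y)Y=4B^2_{11}\nu_2$ and $R(B_{22},X)X=4B^1_{22}\nu_1$. Hence, for every vector $\nu$,
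$$
(\nabla_\nu R)(X,Y,Y,X)\equiv\e\,\big\langle\nu,\ (\partial_2C_1-4B^1_{22})\,\nu_1+(\partial_1C_2-4B^2_{11})\,\nu_2\big\rangle=0
$$
by the second condition in \eqref{cond}.

Choose a smooth basis $X_\e,Y_\e$ of $\sigma_\e$ starting at $X,Y$, with covariant derivatives $X',Y'$ at $\e=0$. Set $\eta_1=\langle Y',\nu_1\rangle$ and $\eta_2=\langle X',\nu_2\rangle$. By \eqref{df},
$$
f^1(X_\e,Y_\e)=2\e\,(C_1\eta_1+C_2\eta_2)+O(\e^2).
$$
The function $f^0$ is the sum of three non-negative terms, one for each factor of $G\times\CP^n\times\CP^n$. The term for the first copy of $\CP^n$ is $\e^2R(Y',\dot\gamma_1,\dot\gamma_1,Y')+O(\e^3)$. The Jacobi operator of $\dot\gamma_1$ is non-negative and has $\nu_1$ as an eigenvector with eigenvalue $4$. The same holds for the second copy, and hence
$$
f^0(X_\e,Y_\e)\ge4\e^2(\eta_1^2+\eta_2^2)+O(\e^3).
$$
Since $4\eta_i^2+2C_i\eta_i\ge-\frac14C_i^2$, the claim follows.
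\end{proof}

For the deformations we will use, $B$ is easy to compute. We identify vectors with covectors.

\begin{lem}\label{second}
Let $\lambda,\theta$ be 1-forms whose restrictions to $T$ have constant coefficients. If $\hat g_\e=\hat g_0+2\e\lambda\theta+O(\e^2)$, then for $U$ tangent to $T$
$$
B(U,U)=\lambda(U)\,\iota_Ud\theta+\theta(U)\,\iota_Ud\lambda .
$$
\end{lem}
\begin{proof}
Let $h=2\lambda\theta$ and let $\nu$ be normal to $T$. The formula for the variation of the Levi-Civita connection gives
$$
\langle B(U,U),\nu\rangle=(\nabla_Uh)(U,\nu)-\tfrac12(\nabla_\nu h)(U,U).
$$
Since $(\nabla_U\lambda)(U)=(\nabla_U\theta)(U)=0$, this equals $\lambda(U)\,d\theta(U,\nu)+\theta(U)\,d\lambda(U,\nu)$. Finally, $\iota_Ud\theta$ and $\iota_Ud\lambda$ are normal, since $d\theta$ and $d\lambda$ restrict to zero on $T$.
\end{proof}

\section{A family of metrics on $\CP^n\times\CP^n$}

We first define some 1-forms. The expressions
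\begin{align*}
\vartheta&=\Im(dw/w)-\alpha_1+\alpha_2,\\
\theta_1&=\Im(\bar w\,y^*dx)-|w|^2\alpha_1,\qquad \theta_2=\Im(w\,x^*dy)-|w|^2\alpha_2
\end{align*}
are invariant under both Hopf actions and vanish on their orbits. They thus define $G$-invariant 1-forms on $M$, where $\vartheta$ is only defined for $w\ne0$. Interchanging the two factors of $M$ interchanges $\theta_1$ and $\theta_2$. We pull these forms back to $G\times M$ by the projection onto $M$. Let $\chi$ be a smooth function of $|w|^2$ which is $0$ near $|w|=0$ and $1$ near $|w|=\frac12$.

Fix $E_1,E_2\in\fg$ and a symmetric endomorphism $P$ of $\fg$, to be specified later. Denoting the points of $G$ by $a$, we define 1-forms on $G\times M$ and functions on $\cO$ by
$$
\lambda_i=\langle\Ad_aE_i,\mu_i\rangle,\qquad F_i(u)=\langle E_i,u\rangle .
$$
Let $\Psi=t\Id+\beta P$, and let $Q_\beta$ be the left invariant metric on $G$ given by $\langle\Psi^{-1}\cdot,\cdot\rangle$. For small $p=(\rho,\beta,\e)\in\R^3$ consider the following metric on $G\times M$:
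\begin{equation}\label{family}
\begin{aligned}
\hat g_p=Q_\beta+g_0&+\rho\,\chi\,\vartheta^2+2\e\,(\lambda_2\theta_1+\lambda_1\theta_2)\\
&+\e^2|w|^2\big\{(1-|w|^2)(\lambda_1^2+\lambda_2^2)+2\lambda_1\lambda_2\big\}.
\end{aligned}
\end{equation}
It is invariant under the free action $b\cdot(a,x,y)=(ba,bx,by)$ of $G$. Hence there is a unique metric $g^p$ on $M$ for which
$$
\pi\colon G\times M\to M,\qquad \pi(a,x,y)=(a^{-1}x,a^{-1}y),
$$
is a Riemannian submersion. For $p=0$ the metric \eqref{family} is the product metric $\hat g_0$ of Section 2, and the quotient is the Cheeger deformation of $g_0$. It converges smoothly to $g_0$ as $t\to0$.

It is convenient to describe planes by their duals. Let $\cP$ be the Grassmann bundle of 2-planes in $T^*M$, and identify $T^*M$ with $TM$ by means of $g_0$. For $\sigma\in\cP$ we let $\kappa_p(\sigma)$ be the sectional curvature, in the metric $g^p$, of the plane which is $g^p$-dual to $\sigma$. This defines a smooth family of functions on the compact manifold $\cP$. For $p=0$, the horizontal lift at $a=1$ of the vector dual to the covector $U$ is
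\begin{equation}\label{horizontal}
\big(-t\,(\mu_1+\mu_2)(U),\ U\big).
\end{equation}

\bigskip
\begin{center}{\it The zero planes of the Cheeger deformation.}\end{center}
\bigskip

We call $\sigma\in\cP$ {\it mixed} if it is spanned by $(\dot\gamma_1,0)$ and $(0,\dot\gamma_2)$ for two unit speed geodesics. The elements $u_i=\mu(\dot\gamma_i)\in\cO$ are then determined up to sign. If they commute, they are diagonal in a common unitary basis, each with two non-zero entries. According to whether the positions of these entries have two, one or no indices in common, we obtain three disjoint sets $Z_1,Z_2,Z_3$ of mixed planes. After reversing and translating the parameters $s_i$, \eqref{geod} gives the following descriptions.

\begin{itemize}
\item[$Z_1$:] Here $u_1=u_2=u$ and $\gamma_1=\gamma_2=\gamma$. We can write $\gamma(s)=\cos s\,e+\sin s\,e'$ with $e,e'$ part of a unitary basis. Then $w=\cos r$, where $r=s_1-s_2$.
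\item[$Z_2$:] Here $\gamma_j(s)=\frac1{\sqrt2}(e^{is}e_j+e^{-is}e_3)$, $j=1,2$, with $e_1,e_2,e_3$ part of a unitary basis. Then $w=\frac12e^{i(s_2-s_1)}$.
\item[$Z_3$:] Here $\gamma_1$ and $\gamma_2$ lie in orthogonal complex 2-planes, and $w=0$. This set is empty if $n=2$.
\end{itemize}

\begin{prop}\label{zero}
The function $\kappa_0$ is non-negative and its zero set is $Z_1\cup Z_2\cup Z_3$. Each $Z_j$ is a compact submanifold of $\cP$, along which $\kappa_0$ vanishes cleanly.
\end{prop}
\begin{proof}
By \eqref{horizontal} and O'Neill's formula there is a constant $c>0$ such that
\begin{equation}\label{lower}
\kappa_0(\sigma)\ge c\,\Big(\sec_{g_0}(\sigma)+\big|[(\mu_1+\mu_2)(U),(\mu_1+\mu_2)(U')]\big|^2\Big),
\end{equation}
where $U,U'$ is a $g_0$-orthonormal basis of $\sigma$. The right hand side vanishes exactly on $Z_1\cup Z_2\cup Z_3$. Conversely, for $\sigma$ in this set the flat \eqref{lift} is horizontal. It thus projects to a flat, and $\kappa_0(\sigma)=0$.

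It remains to show that the $Z_j$ are submanifolds along which the right hand side of \eqref{lower} vanishes cleanly. Since $\CP^n$ has positive curvature, $\sec_{g_0}$ vanishes cleanly along the manifold of mixed planes. This manifold is finitely covered by the product of two copies of the unit tangent bundle, and $(u_1,u_2)$ is a submersion from the cover onto $\cO\times\cO$. On mixed planes the second summand is $|[u_1,u_2]|^2$. The commuting pairs form finitely many $G$-orbits in $\cO\times\cO$. It is hence sufficient to show that, at a commuting pair, the kernel of the differential of $(u_1,u_2)\mapsto[u_1,u_2]$ is tangent to the orbit.

Modulo the tangent space of the orbit, an element of the kernel has the form $(0,[A,u_2])$ with $[u_1,[A,u_2]]=0$. Write $A=A_0+A_1$ with $A_0\in\ker\ad_{u_1}$ and $A_1\perp\ker\ad_{u_1}$. Since $\ad_{u_2}$ preserves this splitting, we have $[A_1,u_2]=0$. Thus our vector equals $([A_0,u_1],[A_0,u_2])$, as required.
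\end{proof}

We fix disjoint tubes $\cU_j$ around $Z_j$ as in Section 1. For all small $p$ we have $\kappa_p>0$ outside of these tubes.

\bigskip
\begin{center}{\it Flats which survive the deformation.}\end{center}
\bigskip

Let $\sigma\in Z_1$, with $\gamma$ and $u$ as above. Set $\tau=s_1+s_2$ and let $\tau_0$ be its value at the base point of $\sigma$. Let $a(\tau)$ be the geodesic in $(G,Q_\beta)$ with $a(\tau_0)=1$ and $\dot a(\tau_0)=-\Psi u$. Then
\begin{equation}\label{drift}
T_\beta(s_1,s_2)=\big(a(s_1+s_2),\ \gamma(s_1),\ \gamma(s_2)\big)
\end{equation}
is a flat for $Q_\beta+g_0$. For $\beta=0$ it agrees with \eqref{lift}, up to the translation of the parameters. Since left translations are isometries, the momentum $\Ad_a\Psi^{-1}(a^{-1}\dot a)$ is constant, and hence equal to $-u$. This says that $T_\beta$ is horizontal. It also shows that $u(\tau)=\Ad_{a(\tau)^{-1}}u$ satisfies $a^{-1}\dot a=-\Psi u(\tau)$, and therefore the Euler equation
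\begin{equation}\label{euler}
\dot u=[\Psi u,u]=\beta\,[Pu,u].
\end{equation}

\begin{prop}\label{survive}
The function $\kappa_p$ and its differential vanish at $\sigma$ in each of the following cases:
\begin{itemize}
\item[(a)] $\sigma\in Z_1$ and $\e=0$.
\item[(b)] $\sigma\in Z_1$, $\beta=0$ and $F_1(u)=F_2(u)=0$.
\item[(c)] $\sigma\in Z_3$ and $\beta=0$.
\end{itemize}
In case (a), the plane dual to $\sigma$ is tangent to the flat $\pi\circ T_\beta$, and $\partial_\e\kappa_p(\sigma)=0$.
\end{prop}
\begin{proof}
We use the flat \eqref{drift} in (a) and (b), and the flat \eqref{lift} in (c). In each case $\hat g_p-(Q_\beta+g_0)$ vanishes to second order on it. Indeed, on $T_\beta$ all Hermitian products among $x,y$ and their derivatives are real, so that $\vartheta,\theta_1,\theta_2$ restrict to zero. This settles (a). If $\beta=0$, then $\Ad_au=u$ along the flat, and hence
\begin{equation}\label{lambda}
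\lambda_i|_{T_0}=F_i(u)\,ds_i ,
\end{equation}
which settles (b). In (c) the function $\chi$ vanishes near the flat and $|w|^2$ vanishes to second order. Furthermore, for a tangent vector $(v_1,v_2)$ of $M$ we have $\theta_1(v_1,v_2)=\Im(\bar w\,y^*v_1)$, and both $w$ and $y^*v_1$ vanish on vectors tangent to the flat. The same argument applies to $\theta_2$.

Thus the surface is a flat for $\hat g_p$, with unchanged dual covectors. In particular it is still horizontal, and it projects to a flat of $g^p$. At $a=1$ the restriction of $\pi$ to $M$ is the identity, so the dual of the tangent plane of the projection is $\sigma$. Lemma \ref{flat} now shows that $\kappa_p$ and $d\kappa_p$ vanish at $\sigma$.

For the last claim, fix $\rho$ and $\beta$. By O'Neill's formula, $\kappa_p(\sigma)$ is at least the curvature of the horizontal lift of the dual plane. The latter is $O(\e^2)$ by Lemma \ref{flat}, since $\lambda_2\theta_1+\lambda_1\theta_2$ restricts to zero on $T_\beta$. As this holds for both signs of $\e$, we have $\partial_\e\kappa_p(\sigma)=0$ at $\e=0$.
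\end{proof}

By Lemma \ref{min} (b), the minimum of $\kappa_p$ on the fibers of $\cU_1$ is thus of the form $\e^2q_p$, for a smooth family of functions $q_p$ on $Z_1$.

\section{Second variations}

We first show that the parameter $\rho$ removes the zero planes in $Z_2$.

\begin{prop}\label{Z2}
For all small $\rho\ne0$ we have $\kappa_{(\rho,0,0)}>0$ on $\cU_2$.
\end{prop}
\begin{proof}
Let $T$ be the flat \eqref{lift} belonging to a plane in $Z_2$. Near $T$ the metric is $\hat g_0+\rho\,\vartheta^2$. From $w=\frac12e^{i(s_2-s_1)}$ we get $\vartheta|_T=ds_2-ds_1$. Thus the induced metric has constant coefficients and $K=0$. Since $d\vartheta=2(\omega_2-\omega_1)$, Lemma \ref{second} gives for $U=U_1X+U_2Y$
$$
B(U,U)=\vartheta(U)\,\iota_Ud\vartheta=2\,(U_2-U_1)(U_2\nu_2-U_1\nu_1),
$$
that is,
$$
B^1=\begin{pmatrix}2&-1\\-1&0\end{pmatrix},\qquad B^2=\begin{pmatrix}0&-1\\-1&2\end{pmatrix}.
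$$
Hence $C_1=C_2=0$, condition \eqref{cond} holds, and $\det B^1=\det B^2=-1$. By Proposition \ref{gain} and O'Neill's formula,
$$
|X\wedge Y|^2\,\kappa_{(\rho,0,0)}(\sigma_\rho)\ge2\rho^2+O(\rho^3)
$$
for every smooth curve $\sigma_\rho$ in $\cP$ starting in $Z_2$. Using constant curves and both signs of $\rho$, we see that the first derivative in $\rho$ vanishes on $Z_2$. Thus Lemma \ref{min} (b) applies, with $\rho$ as the only parameter. Using the curves of minimum points, we see that the resulting coefficient of $\rho^2$ is positive at $\rho=0$. The claim follows from Lemma \ref{min} (c) with $\ell=0$.
\end{proof}

On $Z_1$ the element $u$ is defined up to sign. Therefore
$$
V(u)=\frac{F_1(u)^2+F_2(u)^2}{4(1+2t)}
$$
can be regarded as a function on $\cO$ as well as on $Z_1$.

\begin{prop}\label{Z1}
We have $q_0\ge V$ on $Z_1$.
\end{prop}
\begin{proof}
We apply Proposition \ref{gain} to $\hat g_{(0,0,\e)}$ and the flat $T_0$. Along it $x=\gamma(s_1)$ and $y=\gamma(s_2)$. With $\dot x=\dot\gamma(s_1)$, $\dot y=\dot\gamma(s_2)$ and $r=s_1-s_2$ we have
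$$
w=\dot y^*\dot x=\cos r,\qquad y^*\dot x=-\sin r,\qquad x^*\dot y=\sin r .
$$
On tangent vectors of $M$,
$$
d\theta_1=\Im\big((dx^*\,y+x^*dy)\wedge y^*dx+\bar w\,dy^*\wedge dx\big)-2|w|^2\omega_1 .
$$
Thus $\iota_Xd\theta_1$ and $\iota_Yd\theta_1$ vanish on vectors whose components are orthogonal to the complex span of $e,e'$. They also vanish on $(\dot x,0)$, on $(0,\dot y)$, and on vectors tangent to $G$. The remaining values are
\begin{align*}
d\theta_1(X,\nu_1)&=2\sin^2r-2\cos^2r, & d\theta_1(X,\nu_2)&=\sin^2r+\cos^2r,\\
d\theta_1(Y,\nu_1)&=-\sin^2r+\cos^2r, & d\theta_1(Y,\nu_2)&=0 .
\end{align*}
Interchanging the two factors gives the values for $\theta_2$, and so
\begin{align*}
\iota_Xd\theta_1&=\nu_2-2\cos2r\;\nu_1, & \iota_Yd\theta_1&=\cos2r\;\nu_1,\\
\iota_Yd\theta_2&=\nu_1-2\cos2r\;\nu_2, & \iota_Xd\theta_2&=\cos2r\;\nu_2 .
\end{align*}
The forms $\theta_i$ restrict to zero on $T_0$, the forms $\lambda_i$ are given by \eqref{lambda}, and $B$ depends linearly on the first order change of the metric. Lemma \ref{second} therefore gives
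$$
B(U,U)=F_2U_2\,\iota_Ud\theta_1+F_1U_1\,\iota_Ud\theta_2 .
$$
For $\{i,j\}=\{1,2\}$ this means
$$
B^i_{ii}=0,\qquad B^i_{12}=\tfrac12F_i-F_j\cos2r,\qquad B^i_{jj}=F_j\cos2r .
$$
On functions of $r$ we have $\partial_j=-\partial_i$, which implies the first condition in \eqref{cond}. Furthermore $C_i=F_j\,\partial_i\cos2r$, so that $\partial_jC_i=4F_j\cos2r$. This is the second condition. We obtain
$$
-\det B^i-\tfrac14C_i^2=\tfrac14F_i^2-F_1F_2\cos2r+F_j^2\cos4r .
$$
The induced metric on $T_0$ changes by $\e^2k$, where $k_{ii}=\frac14F_i^2\sin^22r$ and $k_{12}=F_1F_2\cos^2r$. Hence
$$
K=\partial_1\partial_2k_{12}-\tfrac12\partial_1^2k_{22}-\tfrac12\partial_2^2k_{11}=2F_1F_2\cos2r-(F_1^2+F_2^2)\cos4r .
$$
The sum of $K$ and the two previous expressions is $\frac14(F_1^2+F_2^2)$. Since $|X\wedge Y|^2=1+2t$, the claim follows from Proposition \ref{gain} and O'Neill's formula, applied to the curves of minimum points.
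\end{proof}

\begin{proof}[Proof of part (b) of the Theorem]
Let $\beta=0$ and $E_2=0$, and choose $E_1$ with distinct eigenvalues. The critical points of $F_1$ on $\cO$ commute with $E_1$. At such a point $F_1$ is a non-zero multiple of the difference of two eigenvalues of $E_1$, and hence $0$ is a regular value. The equivariant map $Z_1\to\cO/\pm$ is a submersion. Thus $Z_0=\{F_1=0\}$ is a smooth hypersurface in $Z_1$, and $V$ vanishes cleanly along it.

By Proposition \ref{survive} (b) and Lemma \ref{min} (a), the functions $q_{(\rho,0,\e)}$ and their differentials vanish along $Z_0$ for $\e\ne0$, and by continuity also for $\e=0$. By Proposition \ref{Z1}, $q_0$ vanishes cleanly along $Z_0$ and is positive elsewhere. We apply Lemma \ref{min} (a) once more, now to this family of functions on $Z_1$. Together with compactness it shows that $q_{(\rho,0,\e)}>0$ on $Z_1\setminus Z_0$ for all small $\rho,\e$.

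Choose first $\rho\ne0$ and then $\e\ne0$ sufficiently small. Then $\kappa_p>0$ on $\cU_1\setminus Z_0$, and on $\cU_2$ by Proposition \ref{Z2}. By Proposition \ref{survive} (c) and Lemma \ref{min} (a), it is positive on $\cU_3\setminus Z_3$. Thus $\kappa_p\ge0$, with zero set $Z_0\cup Z_3$. The set $Z_3$ lies over $\{w=0\}$. Since $\dim Z_1=\dim\cO+2=\dim M$, the image of $Z_0$ in $M$ is compact and has measure zero. Hence $g^p$ has almost positive curvature. Since $t>0$ was arbitrary, it can be chosen as close to $g_0$ as we like.
\end{proof}

\section{The Euler equation and positive curvature}

From now on $n=2$. Then $Z_3$ is empty, $\dim\fg=8$, and $\cO$ is a regular orbit, of dimension $6$. Let $D$ be the vector field $u\mapsto[Pu,u]$ on $\cO$ and $\phi_\tau$ its flow. The function $V$ has zeros for every choice of $E_1,E_2$. But we can arrange that no trajectory of $D$ stays in its zero set.

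\begin{prop}\label{generic}
One can choose $P,E_1,E_2$ such that $V$ does not vanish identically on any trajectory of $D$.
\end{prop}
\begin{proof}
For $u\in\cO$ and $P\in\Sym(\fg)$, let $u^{(j)}\in\fg$ be the $j$-th derivative of $\phi_\tau(u)$ at $\tau=0$. These are polynomials in $(u,P)$, determined by $u^{(0)}=u$ and
\begin{equation}\label{rec}
u^{(j+1)}=\sum_{l=0}^j\binom jl\,[Pu^{(l)},u^{(j-l)}].
\end{equation}
Consider the real algebraic set
$$
S=\big\{(u,P,E_1,E_2)\ \big|\ \langle E_i,u^{(j)}\rangle=0\ \text{ for } i=1,2,\ 0\le j\le3\big\}
$$
in $\cO\times\Sym(\fg)\times\fg^2$. We claim that it has codimension at least $7$. Since $\dim\cO=6$, its projection to $\Sym(\fg)\times\fg^2$ is then not onto, and every point outside of the image has the required property.

Divide $S$ into semialgebraic subsets according to the largest $d\in\{1,2,3,4\}$ for which $u^{(0)},\dots,u^{(d-1)}$ are linearly independent. For given $(u,P)$ there are at least $2d$ independent linear conditions on $(E_1,E_2)$. This proves the claim for $d=4$. For $d\le3$ it suffices to show that the pairs $(u,P)$ with this value of $d$ form a set of codimension at least $7-2d$.

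On this set the map $\Lambda(u,P)=u^{(0)}\wedge\dots\wedge u^{(d)}$ vanishes. At one of its points, let $W$ be the span of $u^{(0)},\dots,u^{(d-2)}$, with $W=0$ if $d=1$. Replace $P$ by $P+P'$, where $P'$ is symmetric and vanishes on $W$. By \eqref{rec}, the vectors $u^{(0)},\dots,u^{(d-1)}$ do not change, and $u^{(d)}$ changes by $[P'u^{(d-1)},u]$. Since $u^{(d-1)}\notin W$, the vector $P'u^{(d-1)}$ can be any element of $W^\perp$, a space of dimension $9-d$. The kernel of $\ad_u$ has dimension $2$, and the kernel of the exterior product with $u^{(0)}\wedge\dots\wedge u^{(d-1)}$ has dimension $d$. Hence the differential of $\Lambda$ has rank at least $(9-d)-2-d=7-2d$ at this point, which finishes the proof.
\end{proof}

We fix such a choice of $P,E_1,E_2$.

\begin{lem}\label{average}
There exist a smooth function $\varphi$ on $\cO$ and a constant $c>0$ with $V+D^2\varphi\ge c$.
\end{lem}
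\begin{proof}
The open sets $\{V\circ\phi_\tau>0\}$, $\tau\in\R$, cover $\cO$. By compactness there is a $b>0$ such that those with $|\tau|<b$ already do. Set
$$
\varphi=\frac1{4b}\int_{-b}^b(b-|\tau|)^2\;V\circ\phi_\tau\,d\tau .
$$
Integrating by parts twice gives $V+D^2\varphi=\frac1{2b}\int_{-b}^bV\circ\phi_\tau\,d\tau$, which is everywhere positive.
\end{proof}

We now realize $D^2\varphi$ as a first variation of the curvature. If $0<|w|<1$, the points $x$ and $y$ lie on a unique closed geodesic. On this open subset $M'$ of $M$ we thus have smooth maps $r\colon M'\to(0,\frac\pi2)$ and $u\colon M'\to\cO$. Here $r$ is the distance from $y$ to $x$, and $u$ is the value of $\mu$ on the minimal unit speed geodesic from $y$ to $x$. There is exactly one plane of $Z_1$ over each point of $M'$, and these planes are dense in $Z_1$. Choose a smooth function $\psi\colon(0,\frac\pi2)\to[0,1]$ with compact support which is equal to $1$ on $[\frac\pi{12},\frac{5\pi}{12}]$.

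\begin{lem}\label{correct}
Let $p=(\rho,\beta,0)$ be small, with $\beta\ne0$. Then there is a smooth symmetric 2-tensor $k$ on $M$ such that the first variation $\ell$ of the function $\kappa_p$, under the variation $k$ of the metric $g^p$, satisfies
$$
V+\ell\ \ge\ c/4\qquad\text{on } Z_1 .
$$
\end{lem}
\begin{proof}
Let $A(u)=\frac12+\langle\Psi u,u\rangle$. This function is constant on the trajectories of $D$. We define
$$
k=-\frac{A(u)}{\beta^2}\,\psi(r)\,\varphi(u)\,dr^2+\frac c{32}\,\cos4r\;g^p .
$$
The first term has compact support in $M'$, and $\cos4r$ is a polynomial in $|w|^2=\cos^2r$. Thus $k$ is smooth on $M$.

Let $\sigma\in Z_1$ lie over $M'$, and parametrize $\gamma$ such that $s_1-s_2\in(0,\frac\pi2)$ at the base point. By Proposition \ref{survive} (a) and Lemma \ref{flat}, we have $\ell(\sigma)=L(k)$, computed on the flat
$$
\pi\circ T_\beta=a(\tau)^{-1}\big(\gamma(s_1),\gamma(s_2)\big),\qquad\tau=s_1+s_2 .
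$$
Near the base point, the function $r$ restricts to $s_1-s_2$ on this flat, and the map $u$ restricts to the solution $u(\tau)$ of \eqref{euler}. In the linear coordinates $r,\tau$ the induced metric is $\frac12dr^2+A\,d\tau^2$, with $A$ constant. Since $k_{r\tau}=0$ and $\partial_\tau^2\,\varphi(u(\tau))=\beta^2D^2\varphi$, we obtain
$$
\ell(\sigma)=-\frac1A\big(\partial_\tau^2k_{rr}+\partial_r^2k_{\tau\tau}\big)=\psi\,D^2\varphi+\frac c2\cos4r .
$$
Hence, by Lemma \ref{average},
$$
V+\ell=(1-\psi)V+\psi\,(V+D^2\varphi)+\frac c2\cos4r\ \ge\ c\,\Big(\psi+\frac12\cos4r\Big).
$$
At every point either $\psi=1$ or $\cos4r\ge\frac12$, so the right hand side is at least $c/4$. By continuity the estimate holds on all of $Z_1$.
\end{proof}

Notice that $k$ becomes large as $\beta\to0$, whereas $c$ does not depend on $\rho$ or $\beta$.

\begin{proof}[Proof of part (a) of the Theorem]
We have fixed $t$, then $P,E_1,E_2$, and with them $c$. The remaining parameters are chosen in the order $\rho,\beta,\e$.

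Since $q_p$ depends continuously on $p$, Proposition \ref{Z1} implies that
\begin{equation}\label{close}
q_{(\rho,\beta,0)}\ge V-c/8\qquad\text{on }Z_1
\end{equation}
for all $(\rho,\beta)$ in a neighborhood of $0$. Choose $\rho\ne0$ so small that $(\rho,0)$ lies in the interior of this neighborhood and such that $\kappa_{(\rho,0,0)}>0$ outside of the interior of $\cU_1$. This is possible by Propositions \ref{zero} and \ref{Z2}, since $Z_3$ is empty. Next choose $\beta\ne0$ so small that \eqref{close} holds and $\kappa_{(\rho,\beta,0)}$ is still positive on this compact set. With $k$ as in Lemma \ref{correct}, consider the metrics
$$
\tilde g_\e=g^{(\rho,\beta,\e)}+\e^2k .
$$
Their sectional curvatures, regarded as functions on $\cP$, form a smooth family
$$
\tilde\kappa_\e=\kappa_{(\rho,\beta,\e)}+\e^2\ell+O(\e^3).
$$
By \eqref{close} and Lemma \ref{correct} we have $q_{(\rho,\beta,0)}+\ell\ge c/8$ on $Z_1$. Lemma \ref{min} (c) shows that $\tilde\kappa_\e>0$ on $\cU_1$ for all small $\e\ne0$. Outside of $\cU_1$ it is positive for small $\e$ by compactness. Thus $\tilde g_\e$ has positive sectional curvature.

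Finally, $t,\rho,\beta,\e$ can be chosen arbitrarily small in this order. Hence $\tilde g_\e$ can be made arbitrarily $C^\infty$ close to $g_0$.
\end{proof}

\begin{rem*}
For $n\ge3$ the argument stops at the set $Z_3$. By Proposition \ref{survive} (c), neither of the deformations in Section 4 changes the curvature of these planes.
\end{rem*}

\end{document}
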